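\documentclass[12pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Borel bounded distance equivalence]{Bounded distance equivalence and
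equidecomposability by Borel bijections}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A bounded distance equivalence between two Delone sets is usually obtained from
Hall's marriage theorem, which gives no rule for the bijection. We show that a
translation equivariant Borel rule always exists if the translation action on
the joint hull of the two sets is free and uniquely ergodic. We also show that
two bounded Borel subsets of $\R^k$ with nonempty interior that are
equidecomposable by translations are equidecomposable by translations with
Borel pieces. Both statements follow from a Borel max-flow min-cut theorem for
uniquely ergodic actions of $\Z^d$.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

In the theory of aperiodic order the atoms of a solid are modelled by a
\emph{Delone set}, that is, a set $\Lambda\subset\R^d$ whose points keep a
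positive minimal distance and which meets every ball of some fixed radius
\cite{BG}. Delone sets $\Lambda,\Lambda'$ are \emph{bounded distance
equivalent}, or \emph{bde}, if $\sup_p|\varphi(p)-p|<\infty$ for some bijection
$\varphi\colon\Lambda\to\Lambda'$.

The study of this relation began around 1990, both in the physics of
quasicrystals \cite{DO} and in Laczkovich's solution of Tarski's circle
squaring problem \cite{La1,La2}. By now there is a complete criterion: two
Delone sets are bde if and only if, in every finite union of unit cubes, their
numbers of points differ by at most a constant times the surface area
\cite{La2,FSS,SS1}. Frettl\"oh, Garber and Sadun \cite{FGS} and Smilansky and
Solomon \cite{SS1} used it to prove that the hull of a repetitive Delone set
contains either one bde class or continuum many. See \cite{SS2} for a recent
survey.

The criterion says nothing about the bijection. That comes from Hall's marriage
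theorem, and it has to be chosen separately for each of the uncountably many
translation orbits in a hull. So one is led to ask: ``If two Delone sets are
bde, can each point find its partner by looking at the pattern around it?''
Kelly and Sadun \cite{KS} studied this question for local and almost local
rules, and found cohomological obstructions. Here we allow Borel rules, and
show that then there is no obstruction.

The same question has a long history in another form. Let $\Gamma$ be a subgroup
of $\R^k$. Sets $W,W'\subset\R^k$ are \emph{$\Gamma$-equidecomposable} if $W$
has a finite partition whose pieces, translated by elements of $\Gamma$, form a
partition of $W'$. Laczkovich proved that a disc and a square of the same area
are $\R^2$-equidecomposable by showing that their traces on the orbits of a
suitable $\Z^d$-action are bde. Grabowski, M\'ath\'e and Pikhurko \cite{GMP}
made the pieces Lebesgue measurable, Marks and Unger \cite{MU} made them Borel,
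and M\'ath\'e, Noel and Pikhurko \cite{MNP} made them Jordan measurable as well.
These three theorems apply to sets whose boundaries have box dimension less than
$k$. Their proofs use that the discrepancy of a large cube in an orbit is
smaller than its surface area by a power of the side length, which is much more
than bde gives. Gardner \cite{Gar} conjectured that, for measurable sets and
amenable groups, an arbitrary equidecomposition can always be replaced by a
measurable one. Cie\'sla and Sabok \cite{CS} proved this for equidistributed
sets and abelian groups, see also \cite{BKS}. Their method yields Borel pieces
only after a null set has been removed.

Both problems are problems about flows. Let $\Z^d$ act on a set $X$, and write
the action as $(x,z)\mapsto x+z$. A \emph{flow} is a function
$v=(v_1,\dots,v_d)\colon X\to\R^d$, where $v_i(x)$ is the amount sent from $x$
to $x+e_i$. Its \emph{divergence} is
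\[ \dv v(x)=\sum_{i=1}^d\big(v_i(x)-v_i(x-e_i)\big). \]
A continuous action on a compact metric space is \emph{uniquely ergodic} if it
has exactly one invariant Borel probability measure. The following standard
examples are the ones we have in mind, see \cite{BG,SS2}.

\begin{fact}
An action by translations on a torus is uniquely ergodic if its orbits are
dense. The hull of a Delone set of finite local complexity is uniquely ergodic
if and only if the set has uniform patch frequencies.
\end{fact}

Our main result is the following. Inequalities between vectors are meant
coordinatewise.

\begin{thm}\label{thm:main}
Let $\Z^d$ act continuously and uniquely ergodically on a compact metric space
$X$. Let $f\colon X\to\R$ and $c^-,c^+\colon X\to\R^d$ be bounded Borel
functions. Suppose that some flow $v$, not necessarily measurable, satisfies
$\dv v=f$ and $c^-\le v\le c^+$. Then for every $\eps>0$ there is a Borel flow
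$v$ such that, at every point of $X$,
\[ \dv v=f\qquad\text{and}\qquad c^--\eps\le v\le c^++\eps. \]
\end{thm}

By the max-flow min-cut theorem and compactness, the hypothesis says that the
sum of $f$ over any finite subset of an orbit can be carried through the
boundary of that subset. No further discrepancy estimate is assumed. It is well
known how to obtain a Borel flow outside a null set. The content of the theorem
is that the null set can be dealt with as well, and for this we use an idea from
geometric measure theory, namely Alberti's rank one theorem \cite{Alb}.

The \emph{joint hull} $\X$ of Delone sets $\Lambda,\Lambda'$ is the closure of
$\{(\Lambda-t,\Lambda'-t)\mid t\in\R^d\}$, where each factor carries the
Chabauty--Fell topology. It is a compact metric space on which $\R^d$ acts. The
action is free and uniquely ergodic if, for instance, $\Lambda$ is a nonperiodic
repetitive set with uniform patch frequencies and $\Lambda'$ is locally derived
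from $\Lambda$.

\begin{cor}\label{cor:delone}
Suppose that the action on the joint hull $\X$ of $\Lambda$ and $\Lambda'$ is
free and uniquely ergodic. Then $\Lambda$ and $\Lambda'$ are bde if and only if
there is a bounded Borel function $\Phi\colon\X\to\R^d$ such that, for every
$(L,L')\in\X$, the map $p\mapsto p+\Phi(L-p,L'-p)$ is a bijection from $L$ to
$L'$.
\end{cor}

The second consequence is a Borel version of Gardner's conjecture for
translations. Nothing is assumed about the boundaries of the sets.

\begin{cor}\label{cor:equi}
Let $W,W'\subset\R^k$ be bounded Borel sets, at least one of which has nonempty
interior. Let $\Gamma$ be $\R^k$ or a finitely generated dense subgroup of
$\R^k$. If $W$ and $W'$ are $\Gamma$-equidecomposable, then they are
$\Gamma$-equidecomposable with Borel pieces.
\end{cor}

In particular, every Borel set that can be rearranged into a cube by
translations can be rearranged into it with Borel pieces. The Borel circle
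squaring theorem of \cite{MU} is the case in which the first rearrangement is
Laczkovich's. (We do use the rounding step of \cite{MU}.)

Corollary \ref{cor:equi} can be read as a statement about cut-and-project sets.
Let $\cL\subset\R^d\times\R^k$ be a lattice on which both projections $p_1,p_2$
are injective, with $p_2(\cL)$ dense. For a window $W\subset\R^k$ put
$\Lambda(W)=\{p_1(\gamma)\mid\gamma\in\cL,\ p_2(\gamma)\in W\}$. The link between
bde of such sets and equidecomposability of their windows was developed in
\cite{FG,Gre,EGKL}; in \cite{EGKL} measurable pieces are obtained up to null
sets, by means of \cite{CS}.

\begin{cor}\label{cor:cps}
Let $W,W'$ be bounded Borel windows with nonempty interior. The sets
$\Lambda(W+t)$ and $\Lambda(W'+t)$ are bde for all $t\in\R^k$, with a bound
independent of $t$, if and only if $W$ and $W'$ are $p_2(\cL)$-equidecomposable
with Borel pieces.
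\end{cor}

One might hope that Jordan measurable windows admit Jordan measurable pieces.
Proposition \ref{prop:jordan} shows that this is false already for $d=2$ and
$k=1$.

\section{Auxiliary results}

We write $Q_r=[-r,r]^d$, and use the same symbol for the set of integer points
of this cube. The open Euclidean ball is $B(x,r)$, and $sB$ is the ball
concentric with $B$ and $s$ times as large. The Lebesgue measure of a set $E$ is
$|E|$ and its cardinality is $\#E$. The letter $C$ denotes constants that depend
only on $d$. For a flow we put $\|v\|=\sup_{i,x}|v_i(x)|$. Sets of flows on
$\Z^d$ carry the topology of pointwise convergence.

Two standard tools will be used. First, a Borel relation with compact sections
defines a Borel map into the space of compact sets \cite[Thm.~28.8]{Kec}. Second,
if a function on the product of a compact convex set and a convex set is
continuous and convex in the first variable and affine in the second, then
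$\min\sup=\sup\min$ \cite{Fan}.

The next two theorems are needed only for the applications.

\begin{thm}[\cite{GJ}, {\cite[Sec.~5]{MU}}]\label{thm:round}
Consider a free Borel action of $\Z^d$ on a standard Borel space $X$.
\begin{enumerate}
\item[(a)] For every $n$ there is a Borel equivalence relation on $X$ whose
classes are boxes in the orbits, with all side lengths equal to $n$ or $n+1$.
\item[(b)] If $f\colon X\to\Z$ is the divergence of a bounded Borel flow, then it
is the divergence of a bounded integer valued Borel flow on the graph that joins
$x$ to $x+z$ for $0\ne z\in Q_1$.
\end{enumerate}
\end{thm}

In \cite{MU} part (b) is proved for $d\ge2$. For $d=1$ one takes integer parts.

\begin{thm}[\cite{Slu}]\label{thm:grid}
For every free Borel action of $\R^d$ on a standard Borel space there are a Borel
subset $G$ and a free Borel action of $\Z^d$ on $G$ with the following
properties. The set $G$ meets each $\R^d$-orbit in exactly one $\Z^d$-orbit, this
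$\Z^d$-orbit is relatively dense, and its inclusion into the $\R^d$-orbit is
bi-Lipschitz, all with uniform constants.
\end{thm}

Flows and bijections are related as follows; the argument is that of \cite{MU}.
Consider a free Borel action of $\Z^d$ on $X$, and Borel maps $\pi\colon U\to X$
and $\pi'\colon U'\to X$ of standard Borel spaces whose fibres have bounded
cardinality. A bijection $\varphi\colon U\to U'$ is \emph{bounded} if there is
$r$ with $\pi'(\varphi(u))\in\pi(u)+Q_r$ for all $u$.

\begin{lem}\label{lem:bij}
Let $f(x)=\#\pi^{-1}(x)-\#\pi'^{-1}(x)$, and assume $\pi(U)+Q_r=X$ for some $r$.
If there is a bounded bijection, then $f$ is the divergence of a bounded flow. If
$f$ is the divergence of a bounded Borel flow, then there is a bounded Borel
bijection.
\end{lem}
\begin{proof}
For the first claim, send one unit along a shortest path from $\pi(u)$ to
$\pi'(\varphi(u))$, for each $u$. For the second, take the integer flow and the
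boxes of Theorem \ref{thm:round}. The number of points of $U$ over a box is at
least a constant times $n^d$, while the flow through its boundary is
$O(n^{d-1})$. So for large $n$ each box can hand over to each neighbour as many
points of $U$ as the net flow prescribes. Afterwards each box holds exactly as
many points of $U$ as there are points of $U'$ over it, and we match them. All
choices are made among finitely many options, so Borel linear orders make them
Borel.
\end{proof}

The analytic input for Theorem \ref{thm:main} is that two gradients cannot
concentrate on the same small set in two different directions. The lemma below
and its proof are the core of the argument of De Philippis and Rindler
\cite{DPR} for the rank one theorem. Write $B=B(0,1)$.

\begin{lem}\label{lem:rankone}
Let $\xi,\xi'\in\R^d$ be linearly independent. There are no sequences of bounded
functions $\theta_s\ge0$ and Lipschitz functions $u_s,u_s'$ on $4B$ such that
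$\int_{2B}\theta_s=1$, $\sup_s\int_{4B}\theta_s<\infty$,
$|\{\theta_s\ne0\}|\to0$ and
\[ \int_{4B}|\nabla u_s-\theta_s\xi|+|\nabla u_s'-\theta_s\xi'|\longrightarrow0. \]
\end{lem}
\begin{proof}
Suppose there are, and omit the index $s$. Put $E=\nabla u-\theta\xi$. For
$\tau\perp\xi$ we have, as distributions,
\[ |\xi|^2\,\partial_\tau\theta=\partial_\xi(\tau\cdot E)-\partial_\tau(\xi\cdot E). \]
The same holds for $\xi'$, and $\xi^\perp+\xi'^\perp=\R^d$. Hence
$\partial_i\theta=\sum_j\partial_jG_{ij}$ with bounded functions $G_{ij}$ that
tend to $0$ in $L^1(4B)$. Let $\psi\in C_c^\infty(4B)$ be equal to $1$ on $2B$.
Then $\partial_i(\psi\theta)=\sum_j\partial_j(\psi G_{ij})+b_i$, where the $b_i$
are supported in $4B$ and bounded in $L^1$. If $(h_1,\dots,h_d)$ is the gradient
of the fundamental solution of the Laplacian, then
\[ \psi\theta=p+q,\qquad p=\sum_{i,j}\partial_jh_i*(\psi G_{ij}),\qquad
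q=\sum_ih_i*b_i. \]
The functions $p$ tend to $0$ as distributions. They also tend to $0$ in measure,
by the weak type $(1,1)$ estimate for singular integrals \cite[Ch.~II]{Ste}. The
functions $q$ are precompact in $L^1(4B)$, because the $h_i$ are locally
integrable. Since $\psi\theta\to0$ in measure, $q\to0$ in measure, and hence in
$L^1(4B)$. So $\psi\theta\to0$ as distributions on $4B$, which contradicts
$\int\psi^2\theta\ge1$.
\end{proof}

\begin{exam}\label{ex:strip}
The following case shows what can be achieved on a thin set. Consider the
constant flows $(a,b)\in[-1,1]^2$ on $\Z^2$. If we replace $(a,b)$ by $(0,b)$ on
the strip $|z_2|\le r$, the divergence remains zero and the bounds are kept. On
the strip the family has now collapsed to a segment. No bounded change inside a
wider strip collapses it to a point, because the flux $b$ per unit length still
has to cross the strip.
\end{exam}

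\section{Proof of Theorem \ref{thm:main}}

For $x\in X$ let $S_0(x)$ be the set of flows $v$ on $\Z^d$ with
$\dv v(z)=f(x+z)$ and $c^-(x+z)\le v(z)\le c^+(x+z)$ for all $z$. It is nonempty,
compact and convex, and it is a Borel function of $x$. Moving $x$ along its orbit
translates $S_0(x)$. We have to pick an element of a slight enlargement of
$S_0(x)$ without using the position of the origin.

Here is the plan. Outside a null set this can be done by averaging. By unique
ergodicity, each point of the null set lies in infinitely many sets $A_n$ whose
density in every orbit is as small as we like. We show that on any set of very
small density a convex family of flows can be collapsed, as in Example
\ref{ex:strip}: after a modification that hardly affects the bounds, the family
is close to a segment on large cubes around many points of the set. We do this
for $n=1,2,\dots$, with random choices. In the limit the whole family is almost
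surely a segment. A segment has a midpoint, and the expectation of this midpoint
is the flow we want.

We begin with the two statements about the invariant measure $m$. The first is
well known, compare \cite{CS}.

\begin{lem}\label{lem:ae}
There are an invariant Borel set $Z$ with $m(Z)=0$ and a Borel flow $v$ such that
$\dv v=f$ and $c^-\le v\le c^+$ on $X\setminus Z$.
\end{lem}
\begin{proof}
Choose $s^x\in S_0(x)$ as a Borel function of $x$, and put
$v^n(x)=\frac1{\#Q_n}\sum_{z\in Q_n}s^{x-z}(z)$. Then $c^-\le v^n\le c^+$ and
$\dv v^n=f+O(1/n)$. A weak limit point of $(v^n)$ in $L^2(m)$ has the required
properties almost everywhere. Let $Z$ be the union of the orbits on which they
fail.
\end{proof}

\begin{lem}\label{lem:cover}
Let $m(Z)=0$ and let $\delta_1,\delta_2,\ldots>0$. There are closed sets
$A_n\subset X$ and integers $R_n>n$ such that every point of $Z$ lies in
infinitely many $A_n$, and
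\[ \#\{z\in Q_{R_n}\mid x+z\in A_n\}\le\delta_nR_n^d\qquad\text{for all }x\in X. \]
\end{lem}
\begin{proof}
Put $\delta_n'=3^{-d}\delta_n$. Take open sets $O_j\supset Z$ with
$\sum_jm(O_j)<\min\{1,\delta_1'\}$. Cutting $O_j$ along null level sets of
$\dist(\cdot,X\setminus O_j)$, we write it as a countable union of closed sets of
total measure $m(O_j)$. List all these closed sets as $F_1,F_2,\dots$. Choose
$1=i_1<i_2<\cdots$ with $\sum_{i\ge i_n}m(F_i)<\delta_n'$, and let $A_n$ be the
union of the $F_i$ with $i_n\le i<i_{n+1}$. There is a continuous function above
$1_{A_n}$ with integral less than $\delta_n'$. Its averages over cubes converge
uniformly, which gives $R_n$.
\end{proof}

The collapse is carried out in $\R^d$. Let $\cW$ be the set of measurable vector
fields $w$ on $\R^d$ with $|w|\le2\sqrt d$ and with distributional divergence
zero. Let $\cT$ be the set of $u\in C^\infty(\R^d)$ with $\|\nabla u\|_1\le1$.
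For a bounded vector field $V$ put
\[ [V]=\sup_{u\in\cT}\int V\cdot\nabla u. \]
This seminorm is invariant under dilations. It measures how much $V$ must be
changed, in the supremum norm, to become divergence free. We fix a smooth
function $\chi$ with $0\le\chi\le1$ that equals $1$ on $Q_1$ and is supported in
$Q_2$.

\begin{lem}\label{lem:net}
For each $\eta>0$ there is $M$ such that every nonempty subset of $\cW$ contains
elements $w^1,\dots,w^M$ with $\min_i[\chi(w-w^i)]\le\eta$ for all $w$ in the
subset.
\end{lem}
\begin{proof}
If $\bar u$ is the mean of $u$ on $Q_2$, then
$\int\chi w\cdot\nabla u=-\int(u-\bar u)\,w\cdot\nabla\chi$. By the Poincar\'e
inequality and Rellich's theorem, the functions $u-\bar u$ with $u\in\cT$ are
precompact in $L^1(Q_2)$. So $w\mapsto\chi w$ is continuous from the weak$^*$
compact set $\cW$ to the seminorm $[\,\cdot\,]$. Cover its image by $M$ sets of
diameter at most $\eta$.
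\end{proof}

Next we show that a small set is small at many scales. The scales depend on the
position, but only slowly.

\begin{lem}\label{lem:scales}
For each integer $n\ge2$ there is $\delta(n)>0$ with the following property. Let
$A\subset\R^d$ be finite and nonempty, and let $\rho>0$ satisfy
$\rho^d\,\#A\le\delta(n)$. Then there are $\frac1n$-Lipschitz functions
$\ell_1,\dots,\ell_n$ on $\R^d$ and open sets $\Omega_1,\dots,\Omega_{n+1}$ such
that $n^{n-j}\rho\le\ell_j\le1$ and $\ell_{j+1}\le\ell_j/n$ everywhere, and for
$a\in A$
\begin{equation}\label{eq:thin}
B(a,\ell_j(a))\subset\Omega_j,\qquad
|\Omega_{j+1}\cap B(a,4\ell_j(a))|\le C\ell_j(a)^d/n.
\end{equation}
\end{lem}
\begin{proof}
Put $\Omega_{n+1}=\bigcup_{a\in A}B(a,\rho)$. For $j=n,\dots,1$ let $\Omega_j$ be
the union of all open balls $B'$ with $|B'\cap\Omega_{j+1}|>n^{-d-1}|B'|$. By the
maximal inequality, $|\Omega_1|\le C(3^dn^{d+1})^n\delta(n)$. Let
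$D_j=\dist(\cdot,\R^d\setminus\Omega_j)$ and
\[ \ell_j=\max\{D_j/n,\ n^{n-j}\rho\}. \]
If a ball $B'$ lies in $\Omega_{j+1}$, then $nB'\subset\Omega_j$. So
$D_j\ge nD_{j+1}$. This gives $\ell_{j+1}\le\ell_j/n$, and also $\ell_j=D_j/n$ on
$A$. In particular $\sup\ell_1\le\sup D_1\le1$ if $\delta(n)$ is small. The ball
$B(a,2D_j(a))=B(a,2n\ell_j(a))$ is not contained in $\Omega_j$. Hence
$\Omega_{j+1}$ fills at most the fraction $n^{-d-1}$ of it, and \eqref{eq:thin}
follows.
\end{proof}

We also need to smooth at such a variable scale. Fix a smooth probability density
$\phi$ supported in the unit ball. For a positive function $\ell$ put
\[ K_\ell h(x)=\int h(x+\ell(x)z)\,\phi(z)\,dz, \]
and let $K_\ell^*$ be the adjoint operator on finite measures. Absolutely
continuous measures are identified with their densities.

\begin{lem}\label{lem:smooth}
Let $\ell$ be positive and $\frac1n$-Lipschitz, $n\ge2$. Then
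$\|\ell\,\nabla K_\ell h\|_\infty\le C\|h\|_\infty$ for all bounded $h$. For each
$u\in\cT$ there is a locally Lipschitz function $\tilde u$ with
\[ \|\nabla\tilde u-K_\ell^*\nabla u\|_1\le C/n\qquad\text{and}\qquad
\|(u-\tilde u)/\ell\|_1\le C. \]
\end{lem}
\begin{proof}
For the first claim, differentiate the kernel $\ell(x)^{-d}\phi((y-x)/\ell(x))$
in $x$. For $|z|\le1$ the map $\Psi_z(x)=x+\ell(x)z$ is a bi-Lipschitz
homeomorphism of $\R^d$ whose derivative is within $1/n$ of the identity, and
$\ell\circ\Psi_z\ge\ell/2$. Put $\tilde u=\int u\circ\Psi_z^{-1}\,\phi(z)\,dz$.
Both $\nabla(u\circ\Psi_z^{-1})$ and the push-forward of the measure $\nabla u$
under $\Psi_z$ are of the form $(I+O(1/n))(\nabla u)\circ\Psi_z^{-1}$. Averaging
over $z$ gives the first estimate. The second follows from
\[ \int\frac{|u-u\circ\Psi_z^{-1}|}{\ell}\le C\int\frac{|u\circ\Psi_z-u|}{\ell}
\le C\int_0^1\!\!\int|\nabla u|\circ\Psi_{tz}\,dx\,dt\le C. \qedhere \]
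\end{proof}

Let $\cP$ be the set of nonnegative $M\times M$ matrices with row sums one, and
let $\cP_2\subset\cP$ consist of those with at most two nonzero columns. We use
the norm $|\lambda|=\sum_{i,l}|\lambda_{il}|$. A matrix in $\cP_2$ moves $M$
given points onto the segment between two of them. The following proposition is
the main step of the proof.

\begin{prop}\label{prop:collapse}
For all $M$ and $\eta>0$ there is $\delta\in(0,1)$ with the following property.
Let $w^1,\dots,w^M\in\cW$, let $\mu$ be a probability measure on a finite set
$A\subset[-1,1]^d$, and let $\rho>0$ satisfy $\rho^d\,\#A\le\delta$. Then there
is a $\frac1\rho$-Lipschitz map $\lambda\colon\R^d\to\cP$ such that
\[ \Big[\chi\sum_l(\lambda-I)_{il}\,w^l\Big]\le\eta\quad(1\le i\le M)
\qquad\text{and}\qquad\int\dist(\lambda,\cP_2)\,d\mu\le\eta. \]
\end{prop}
\begin{proof}
Suppose not. For each $n\ge8$ take a counterexample $w_n^l,\mu_n,A_n,\rho_n$ with
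$\rho_n^d\,\#A_n\le\delta(n)$, and apply Lemma \ref{lem:scales} to it. We omit
the index $n$ from $\ell_j$ and $\Omega_j$, and write $K_j$ for $K_{\ell_j}$. All
limits in $n$ are taken along a fixed nonprincipal ultrafilter, and ``most $n$''
refers to this ultrafilter.

\emph{Step 1: a limit space.} Let $\cA_j$ be the set of uniformly bounded
sequences $g=(g_n)$ of locally Lipschitz functions on $\R^d$ with
$\sup_{n\ge j}\|\ell_j\nabla g_n\|_\infty<\infty$. Then
$\chi\in\cA_1\subset\cA_2\subset\cdots$. The union $\cA$ is an algebra that
contains the constants and is closed under composition with Lipschitz maps. By
Gelfand's theorem its uniform closure is $C(Y)$ for a compact Hausdorff space
$Y$. A sequence of signed or vector measures $\sigma_n$ on $\R^d$ of bounded
total variation defines a Radon measure $\sigma=\lim\sigma_n$ on $Y$, by
$\int g\,d\sigma=\lim\int g_n\,d\sigma_n$. Put $\mu=\lim\mu_n$, and note that
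$\chi=1$ almost everywhere for $\mu$. We write $d\sigma/d\mu$ for the density of
the part of $\sigma$ that is absolutely continuous with respect to $\mu$. A
\emph{limit gradient} is a measure $T=\lim\nabla u_n$ with $u_n\in\cT$.

If $h=(h_n)$ is any uniformly bounded sequence of measurable functions, then
$K_kh=(K_kh_n)$ belongs to $\cA_k$ by Lemma \ref{lem:smooth}. (The terms with
$n<k$ are set to zero.) If $g\in\cA_j$ and $k>j$, then $g_n$ varies by $O(1/n)$
on every ball $B(x,4\ell_k(x))$. In particular
\begin{equation}\label{eq:comm}
\|K_k(g_nh_n)-g_nK_kh_n\|_\infty=O(1/n).
\end{equation}

\emph{Step 2: fluxes.} Fix a sequence of indices $k\to\infty$ along which each
$K_kw^l$ converges weakly in $L^2(\mu)$, to $\bar w^l$ say. Let
$T=\lim\nabla u_n$ be a limit gradient and let
$F^l=\lim\chi\,w_n^l\cdot\nabla u_n$. We claim that
\begin{equation}\label{eq:flux}
\frac{dF^l}{d\mu}=\bar w^l\cdot\frac{dT}{d\mu}.
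\end{equation}
Let $g\in\cA_j$ and $k>j$, and take $\tilde u_n$ from Lemma \ref{lem:smooth} with
$\ell=\ell_k$. As $w_n^l$ is divergence free,
\[ \int\chi g_n\,w_n^l\cdot\nabla(u_n-\tilde u_n)
=-\int\frac{u_n-\tilde u_n}{\ell_k}\;w_n^l\cdot\ell_k\nabla(\chi g_n)=O(1/n). \]
By Lemma \ref{lem:smooth} and \eqref{eq:comm},
\[ \int\chi g_n\,w_n^l\cdot\nabla\tilde u_n
=\int\chi g_n\,K_kw_n^l\cdot\nabla u_n+O(1/n). \]
Therefore $\int g\,dF^l=\int g\chi\,K_kw^l\cdot dT$ for all $k>j$. Let $T^s$ be
the singular part of $T$. Let $k\to\infty$ along a subsequence of the fixed
sequence for which $K_kw^l$ also converges weakly in $L^2(|T^s|)$. Since these
functions are uniformly bounded, they converge against all $L^1$ functions. So
$F^l$ is the sum of $(\bar w^l\cdot dT/d\mu)\,\mu$ and a measure that is
absolutely continuous with respect to $|T^s|$. This proves \eqref{eq:flux}.

\emph{Step 3: there is only one direction.} We claim that for any two limit
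gradients $T=\lim\nabla u_n$ and $T'=\lim\nabla u_n'$ the vectors $dT/d\mu$ and
$dT'/d\mu$ are linearly dependent almost everywhere. Otherwise the essential
range of this pair contains a linearly independent pair $(\xi,\xi')$. Put
$\sigma=|T-\xi\mu|+|T'-\xi'\mu|$ and let $\kappa>0$. Then some Borel set has
$\sigma$-measure less than $\kappa$ times its $\mu$-measure. Approximating its
indicator function in $L^1(\sigma+\mu)$, we find $j$ and $g\in\cA_j$ with
$0\le g\le1$ and
\[ \int g\,d\sigma<\kappa\int g\,d\mu. \]
Let $k=j+2$ and $\theta_n=K_k^*\mu_n$. This is a bounded nonnegative function
that vanishes outside $\Omega_{j+2}$. Take $\tilde u_n,\tilde u_n'$ from Lemma
\ref{lem:smooth} with $\ell=\ell_k$, and put $E_n=\nabla\tilde u_n-\theta_n\xi$
and $E_n'=\nabla\tilde u_n'-\theta_n\xi'$. Let $h_n$ be a measurable unit vector
field with $h_n\cdot E_n=|E_n|$. Lemma \ref{lem:smooth} and \eqref{eq:comm} give
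\[ \lim\int g_n|E_n|=\lim\int K_k(g_nh_n)\cdot d(\nabla u_n-\xi\mu_n)
=\int g\,K_kh\cdot d(T-\xi\mu)\le\int g\,d|T-\xi\mu|. \]
The same holds for $E_n'$, and $\lim\int g_n\theta_n=\int g\,d\mu$. Thus the
functions $H_n=|E_n|+|E_n'|+\kappa\theta_n$, which are bounded in $L^1$, satisfy
\begin{equation}\label{eq:H}
\lim\int g_nH_n<2\kappa\int g\,d\mu.
\end{equation}

Put $B_a=B(a,\ell_{j+1}(a))$. Choose a maximal set of points $a\in A_n$ for which
the balls $\frac14B_a$ are disjoint. Since $\ell_{j+1}$ is $\frac18$-Lipschitz,
the chosen balls $B_a$ cover $A_n$, and the balls $4B_a$ have multiplicity at
most $C$. On each of them $g_n$ is constant up to $O(1/n)$. Hence
\[ \sum_ag_n(a)\int_{4B_a}H_n\le C\int g_nH_n+O(1/n),\qquad
\int g_n\,d\mu_n\le\sum_ag_n(a)\mu_n(B_a)+O(1/n). \]
By \eqref{eq:H}, for most $n$ there is $a$ with
\[ \int_{4B_a}H_n<2C\kappa\,\mu_n(B_a)\le2C\kappa\int_{2B_a}\theta_n. \]
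Take such an $n\ge1/\kappa$. Rescale $B_a$ to the unit ball $B$, and multiply the
functions by constants so that $\int_{2B}\theta=1$. We obtain functions
$\theta,u,u'$ on $4B$ with
\[ \int_{4B}\theta\le C,\qquad
\int_{4B}|\nabla u-\theta\xi|+|\nabla u'-\theta\xi'|\le C\kappa,\qquad
|\{\theta\ne0\}|\le C\kappa, \]
where the last bound is \eqref{eq:thin}. For $\kappa\to0$ this contradicts Lemma
\ref{lem:rankone}, and the claim is proved.

Now choose countably many limit gradients such that the union of the sets
$\{dT/d\mu\ne0\}$ has the largest possible measure. On this union let $\nu$ be
the first nonzero one among these densities, normalised to length one, and
elsewhere let $\nu=e_1$. By the claim, for every limit gradient $T$ the density
$dT/d\mu$ is a scalar multiple of $\nu$ almost everywhere. (The field $\nu$ is an
analogue of the direction fields attached to singular measures and null sets in
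\cite{Alb,ACP,AM}.)

\emph{Step 4: duality.} Put $t_l=\bar w^l\cdot\nu$. At each point of $Y$, every
$t_i$ is a convex combination of the smallest and the largest of the numbers
$t_1,\dots,t_M$. This gives a Borel map $\lambda^*\colon Y\to\cP_2$ with
\begin{equation}\label{eq:fix}
\sum_l(\lambda^*-I)_{il}\,t_l=0\qquad(1\le i\le M).
\end{equation}
In $L^1$ of any finite Radon measure, a Borel map $Y\to\cP$ can be approximated
by $\cP$-valued maps with entries in $\cA$: approximate the entries, and compose
with a Lipschitz retraction onto $\cP$. Choose such a map
$\lambda^0=(\lambda_n^0)$ with $\int|\lambda^0-\lambda^*|\,d\mu\le\eta/4$. Then
$\int\dist(\lambda_n^0,\cP_2)\,d\mu_n<\eta/2$ for most $n$.

Let $\mathcal C_n$ be the set of $\frac1{\rho_n}$-Lipschitz maps $\R^d\to\cP$. It
is convex, and compact for locally uniform convergence. Since we started from
counterexamples, for most $n$ we have
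\[ \sum_i\Big[\chi\sum_l(\lambda-I)_{il}\,w_n^l\Big]
+\int|\lambda-\lambda_n^0|\,d\mu_n>\frac\eta2\qquad
\text{for all }\lambda\in\mathcal C_n. \]
By the minimax theorem there are $u_n^1,\dots,u_n^M\in\cT$ such that
\[ \sum_{i,l}\int(\lambda-I)_{il}\,\chi\,w_n^l\cdot\nabla u_n^i
+\int|\lambda-\lambda_n^0|\,d\mu_n>\frac\eta2\qquad
\text{for all }\lambda\in\mathcal C_n. \]
For the remaining $n$ put $u_n^i=0$, and let
$F^{il}=\lim\chi\,w_n^l\cdot\nabla u_n^i$. If $\lambda=(\lambda_n)$ is
$\cP$-valued with entries in $\cA_j$, then $\lambda_n\in\mathcal C_n$ for large
$n$, because $\ell_j\ge n^{n-j}\rho_n$. Hence
\begin{equation}\label{eq:dual}
\sum_{i,l}\int(\lambda-I)_{il}\,dF^{il}+\int|\lambda-\lambda^0|\,d\mu\ge\frac\eta2.
\end{equation}
By approximation, \eqref{eq:dual} holds for all Borel maps
$\lambda\colon Y\to\cP$. Take a $\mu$-null set that carries the singular parts of
all $F^{il}$. Put $\lambda=I$ on this set and $\lambda=\lambda^*$ elsewhere. By
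\eqref{eq:flux} and Step 3 we have $dF^{il}/d\mu=\alpha_it_l$ with functions
$\alpha_i\in L^1(\mu)$. So the sum in \eqref{eq:dual} vanishes by \eqref{eq:fix},
while the other term is at most $\eta/4$. This is a contradiction.
\end{proof}

We return to the lattice. For a flow $w$ on $\Z^d$ define a vector field $\hat w$
as follows. On the unit cube centred at $z$, the component $\hat w_i$ is the
affine function of the $i$-th coordinate that takes the values $w_i(z-e_i)$ and
$w_i(z)$ on the lower and upper face. If $\dv w=0$, then $\hat w$ is divergence
free. For a continuous function $g$ on $\R^d$ let $g\odot w$ be the flow obtained
by multiplying $w_i(z)$ by the mean of $g$ over the face between $z$ and $z+e_i$.

\begin{lem}\label{lem:lattice}
Let $R\ge2$ be an integer. Let $V=\sum_lg_l\odot w^l$ be a finite sum, where the
$w^l$ are bounded flows and the $g_l$ are continuous and supported in $Q_{2R}$.
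Then there is a flow $b$ that vanishes outside $Q_{3R}$, with $\dv b=\dv V$ and
$\|b\|\le C\big[\sum_lg_l\hat w^l\big]$.
\end{lem}
\begin{proof}
Put $V'=\sum_lg_l\hat w^l$. For a function $u$ on the integer points of $Q_{3R}$
let $\nabla u$ be its gradient on the edges of this cube. By the Hahn--Banach
theorem it suffices to prove $\sum V\cdot\nabla u\le C[V']\,\|\nabla u\|_1$. We
may assume that $u$ has mean zero. Extend $u$ so that it is constant on unit
cubes. Multiply it by a smooth function that equals $1$ near $Q_{2R}$, is
supported in $Q_{3R}$ and has gradient at most $C/R$. By the Poincar\'e
inequality the product has total variation at most $C\|\nabla u\|_1$, and so have
its mollifications $u_s$. The component $V_i'$ is continuous at the interior
points of all faces orthogonal to $e_i$. Hence
$\int V'\cdot\nabla u_s\to\sum V\cdot\nabla u$.
\end{proof}

Let $\cK$ be the space of nonempty compact convex sets of flows $v$ on $\Z^d$
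with $\|v\|\le1$, all elements of one set having the same divergence. Fix
$r\in\N$ and $\eps\in(0,1)$. A \emph{marking} of $Q_R$ selects some points
$a\in Q_R$, and for each of them a segment $\Sigma_a$ in the space of flows on
$a+Q_r$, whose endpoints have all coordinates in $\frac\eps2\Z\cap[-1,1]$. There
are finitely many markings of $Q_R$. A marking is \emph{admissible} for
$S\in\cK$ if for every $v\in S$ there is a flow $v'$ such that
\begin{enumerate}
\item[(i)] $\dv v'=\dv v$, and $v'=v$ outside $Q_{3R}$;
\item[(ii)] on every cube $z+Q_r$, $v'$ is within $\eps$ of some element of $S$;
\item[(iii)] for every marked point $a$, on $a+Q_r$ the flow $v'$ is within
$\eps$ of some element of $\Sigma_a$.
\end{enumerate}
Distances are taken in the supremum norm. By compactness, the set of $S$ for
which a given marking is admissible is closed in $\cK$.

\begin{lem}\label{lem:marking}
There is $\delta=\delta(r,\eps)>0$ with the following property. Let $S\in\cK$,
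$R\in\N$ and $A\subset Q_R\cap\Z^d$ with $\#A\le\delta R^d$. Then there is a
probability distribution on the admissible markings under which each point of $A$
is marked with probability at least $\frac12$. It can be chosen as a Borel
function of $(S,A)$.
\end{lem}
\begin{proof}
Let $\eta$ be a small multiple of $\eps$, depending only on $d$. Take $M$ from
Lemma \ref{lem:net} and $\delta'$ from Proposition \ref{prop:collapse}, and put
$\rho=(r+1)/\eta$ and $\delta=\delta'\rho^{-d}$. The empty marking is admissible,
so we may assume $A\ne\varnothing$. Then $R\ge\rho$. Write
$\chi_R=\chi(\cdot/R)$ and fix $v^0\in S$. By Lemma \ref{lem:net}, rescaled by
the factor $R$, there are $v^1,\dots,v^M\in S$ such that each $v\in S$ has an
index $i$ with $[\chi_R(\hat v^i-\hat v)]\le\eta$.

Let $\mu$ be a probability measure on $A$. Apply Proposition \ref{prop:collapse},
rescaled in the same way, to the fields $\hat v^l-\hat v^0$. It gives a
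$\frac1\rho$-Lipschitz map $\lambda$. We mark the points $a\in A$ with
$\dist(\lambda(a),\cP_2)\le2\eta$; they have $\mu$-measure at least $\frac12$.
For such a point take a nearest matrix in $\cP_2$, supported on the columns $l$
and $l'$ say. Let $\Sigma_a$ be the segment from $v^l$ to $v^{l'}$, restricted to
$a+Q_r$, with its endpoints rounded by at most $\eps/2$.

This marking is admissible. Given $v\in S$ and its index $i$, put
\begin{align*}
v''&=(1-\chi_R)\odot v+\sum_l(\chi_R\lambda_{il})\odot v^l\\
&=v+\chi_R\odot(v^i-v)+\sum_l\big(\chi_R(\lambda-I)_{il}\big)\odot(v^l-v^0).
\end{align*}
By the second line and Lemma \ref{lem:lattice} there is a flow $b$ with
$\|b\|\le C\eta$ such that $v'=v''-b$ satisfies (i). By the first line, on
$z+Q_r$ the flow $v''$ is within $C(r+1)/\rho=C\eta$ of
\[ (1-\chi_R(z))\,v+\chi_R(z)\sum_l\lambda_{il}(z)\,v^l\in S. \]
This gives (ii). It also gives (iii), since $\chi_R(a)=1$ for $a\in A$.

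So for every $\mu$ some admissible marking marks half of $\mu$. The minimax
theorem for finite games now yields the distribution. It can be chosen to depend
only on $A$ and on the finite set of admissible markings, and is then Borel.
\end{proof}

We are ready to put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
After scaling we may assume $\|c^\pm\|\le\frac12$ and $\eps\le\frac12$. Let $Z$
be as in Lemma \ref{lem:ae}. It remains to define the flow on $Z$. Put
$\eps_n=2^{-n}\eps$, let $\delta_n=\delta(n,\eps_n)$ be given by Lemma
\ref{lem:marking}, and take $A_n$ and $R_n$ from Lemma \ref{lem:cover}.

Fix $x\in Z$. Starting with $S_0=S_0(x)$ we define random sets $S_n\in\cK$. Given
$S_{n-1}$, choose a coset $G_n$ of $8R_n\Z^d$ in $\Z^d$ uniformly at random.
Then, independently for each $y\in G_n$, regard $y$ as the origin and draw a
marking of $y+Q_{R_n}$ according to Lemma \ref{lem:marking}. Here we use the
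parameters $r=n$ and $\eps_n$, the family $S_{n-1}$, and the set of
$z\in y+Q_{R_n}$ with $x+z\in A_n$. Let $S_n$ be the set of all flows with
divergence $f(x+\cdot)$ that are within $\eps_n$ of $S_{n-1}$ on every cube
$z+Q_n$, and within $\eps_n$ of $\Sigma_a$ on $a+Q_n$ for every point $a$ marked
at this stage.

The set $S_n$ is compact and convex, and its elements exceed the bounds $c^\pm$
by at most $\eps_1+\dots+\eps_n$. It is also nonempty. Indeed, take
$v\in S_{n-1}$ and carry out the modifications provided by admissibility in all
cubes $y+Q_{3R_n}$ at once. A cube $z+Q_n$ meets at most one of them, so the
result lies in $S_n$. Thus $S_n\in\cK$.

Let $S_\infty$ be the set of flows that have divergence $f(x+\cdot)$, exceed the
bounds $c^\pm$ by at most $\eps$, and satisfy for every $n$ the condition
\begin{equation}\label{eq:limit}
v\text{ is within $2\eps_n$ of $\Sigma_a$ on $a+Q_n$, for all $a$ marked at stage $n$.}
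\end{equation}
For $n'\ge n$ every element of $S_{n'}$ satisfies \eqref{eq:limit}, because
$\eps_n+\dots+\eps_{n'}\le2\eps_n$. So $S_\infty$ is nonempty, compact and
convex.

Whenever $x\in A_n$, the origin is marked at stage $n$ with probability at least
$\frac12\cdot4^{-d}$, conditionally on the earlier stages. Since $x$ lies in
infinitely many $A_n$, the origin is almost surely marked infinitely often. In
that case, by \eqref{eq:limit}, the restriction of $S_\infty$ to any finite set
lies arbitrarily close to a segment, and is therefore contained in a line. Hence
$S_\infty$ is itself a segment, possibly a single point. Let $V^x$ be the
expectation of its midpoint. This is a flow on $\Z^d$ with divergence
$f(x+\cdot)$ that exceeds the bounds by at most $\eps$.

The random choices can be generated in a Borel way from a sequence $\omega$ of
independent uniform variables. The sets $S_n$ and $S_\infty$ are compact sections
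of Borel relations, and so are Borel functions of $(x,\omega)$. Each coordinate of
the midpoint is the mean of the maximum and the minimum of that coordinate on
$S_\infty$. Therefore $x\mapsto V^x$ is Borel. Finally, the construction does not
refer to the origin, because the cosets $G_n$ are uniformly distributed. So the
law of $S_\infty$ for $x+z$ is the translate of the law for $x$, and
$V^{x+z}(0)=V^x(z)$. Hence $v(x)=V^x(0)$ is the required flow on $Z$.
\end{proof}

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:delone}]
The condition is clearly sufficient. Suppose that $\Lambda$ and $\Lambda'$ are
bde. By a diagonal argument all pairs $x=(L,L')\in\X$ are bde with the same
bound. Write $x+t=(L-t,L'-t)$, and let $m$ be the invariant measure.

The action has only countably many eigenvalues in $L^2(m)$. After rescaling
$\R^d$ we may assume that none of them lies in $\Z^d\setminus\{0\}$. Then $m$ is
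ergodic for the subgroup $\Z^d$. If $m'$ is any $\Z^d$-invariant probability
measure, the average of its translates over $[0,1)^d$ equals $m$. By ergodicity
almost all these translates equal $m$, and so $m'=m$. Thus $\Z^d$ acts uniquely
ergodically.

Let $U=\{(x,p)\mid p\in L\cap[0,1)^d\}$, define $U'$ likewise, and project both
sets to $\X$. Lemma \ref{lem:bij} and Theorem \ref{thm:main} give a bounded Borel
bijection $U\to U'$. This is a Borel family of bijections
$\varphi_x\colon L\to L'$ of uniformly bounded displacement that is equivariant
under $\Z^d$. For $p\in L$ and $p'\in L'$ put
\[ \kappa_x(p,p')=\big|\{t\in[0,1)^d\mid\varphi_{x+t}(p-t)=p'-t\}\big|. \]
These weights are Borel and equivariant under all of $\R^d$. They vanish if
$|p-p'|$ is large, and they sum to one in each variable.

Now take $G\subset\X$ from Theorem \ref{thm:grid}. Let $U=\{x\mid0\in L\}$ and
$U'=\{x\mid0\in L'\}$, and map each of their points to the nearest point of $G$
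in its orbit, breaking ties lexicographically. Send the weights $\kappa$ along
lattice paths in $G$, adjusting one coordinate after the other. This gives a
bounded Borel flow as required in Lemma \ref{lem:bij}, and so a bounded Borel
bijection $U\to U'$. Write it as $x\mapsto x+\Phi(x)$, and put $\Phi=0$ outside
$U$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:equi} and \ref{cor:cps}]
Any finite set of translations lies in a finitely generated dense subgroup, so we
may assume that $\Gamma$ is one. Let $W$ have nonempty interior. In a basis of the
free abelian group $\Gamma$ choose $k$ elements that span a lattice $\Gamma_0$ in
$\R^k$. The other elements generate a free action of some $\Z^d$ on the torus
$X=\R^k/\Gamma_0$, with dense orbits. Let $\pi$ and $\pi'$ be the projections of
$W$ and $W'$ to $X$. Finitely many translates of $\pi(W)$ cover $X$. Since $W$
and $W'$ are bounded, a bijection $W\to W'$ is bounded if and only if its
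displacements form a finite subset of $\Gamma$. So Corollary \ref{cor:equi}
follows from Lemma \ref{lem:bij} and Theorem \ref{thm:main}.

For Corollary \ref{cor:cps} let $\Gamma=p_2(\cL)$. The points of $\Lambda(W+t)$
correspond to the points of $W$ in the coset $\Gamma-t$. Only finitely many
elements of $\cL$ have both projections in given bounded sets. Hence, choosing one
$t$ in each coset, we see that uniform bde is equivalent to
$\Gamma$-equidecomposability with arbitrary pieces. Now apply Corollary
\ref{cor:equi}.
\end{proof}

Finally we show that, for a given group, Borel pieces cannot be improved to
Jordan measurable ones.

\begin{prop}\label{prop:jordan}
Let $1,\alpha,\beta$ be rationally independent and $\Gamma=\Z+\alpha\Z+\beta\Z$.
There are sets $W,W'\subset(0,1)$, each a union of intervals that accumulate only
at $0$, which are $\Gamma$-equidecomposable with Borel pieces but not with Jordan
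measurable pieces, not even up to null sets.
\end{prop}
\begin{proof}
Let $z\in\Z^2$ act on $X=\R/\Z$ by adding $z_1\alpha+z_2\beta$; we keep the
notation $x+z$. Fix a smooth $u\ge0$ supported in $(0,1)^2$ with $\int u=1$, and
put $\sigma_Lf(x)=\frac1L\sum_zu(z/L)f(x+z)$. If $v$ is a Riemann integrable
flow, then summation by parts, equidistribution and $\int\nabla u=0$ give
\begin{equation}\label{eq:riemann}
\|\sigma_L\dv v\|_\infty\to0\qquad(L\to\infty).
\end{equation}

Fix $y\in X$ outside the orbit of $0$. For $n=1,2,\dots$ we choose an open
interval $J_n$, an integer $N_n$ and a closed interval $I_n$ around $y$. We write
$L_n=N_n^2$ and $D_n=100\cdot2^nL_n$. First choose $J_n$ with closure in
$(0,1/n)$, disjoint from $J_j$ and from $I_j+Q_{D_j}$ for all $j<n$. Take $N_n$
so large that every $N_n\times N_n$ square in an orbit meets $J_n$, and that
$L_n\ge2\sum_{j<n}D_j$. Divide $[0,L_n)^2$ and $[L_n,2L_n)\times[0,L_n)$ into
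such squares, and pick in each of them one point $z$ with $y+z\in J_n$. This
gives sets $Z_n^+$ and $Z_n^-$ of $L_n$ points each. Choose $I_n$ so short that
$I_n+Z_n^\pm\subset J_n$, and that the intervals $I_n+z$ with $z\in Q_{D_n}$ are
disjoint, avoid $0$, and have total length at most $2^{-n}|I_{n-1}|$, where
$|I_0|=1$.

Let $f_n$ be $\pm1$ on $I_n+Z_n^\pm$ and zero elsewhere. Spread each of these
charges evenly over its small square, and then move the mass horizontally. This
gives a step function flow $v^n$ supported in $I_n+Q_{2L_n}$, with $\dv v^n=f_n$
and $\|v^n\|\le2$. By \eqref{eq:riemann} we may also require of $N_n$ that
$\|\sigma_{L_n}(f_1+\dots+f_{n-1})\|_\infty\le\frac14$. Put
$W=\bigcup_n(I_n+Z_n^+)$ and $W'=\bigcup_n(I_n+Z_n^-)$, so that
$f=1_W-1_{W'}=\sum_nf_n$.

We reroute $v^n$ around the earlier flows. For $j=n-1,\dots,1$ in turn, and each
$x\in I_j$, do the following. The current flow $v$ is divergence free on
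$x+Q_{D_j}$, so there it is the rotated gradient of a function $h$ on the dual
lattice. Let $h(o)=0$ at a dual vertex $o$ next to $x$, so that
$|h(p)|\le\|v\|\,|p-o|_1$. Truncate $h$ at the levels
\[ \pm(1+2^{-j})\,\|v\|\,\max\{|p-o|_1-10L_j,\,0\}. \]
This changes nothing near the boundary of the square. It makes the flow vanish on
$x+Q_{4L_j}$, and increases its norm at most by the factor $1+2^{-j}$. Squares on
which the flow is zero are not changed, so step $j$ spreads the support by at most
$2D_j$. The final flow therefore has divergence $f_n$ and norm at most $6$, is
supported in $I_n+Q_{3L_n}$, and vanishes on $I_j+Q_{3L_j}$ for all $j<n$. These
flows have disjoint supports, and their sum is a bounded flow with divergence $f$.
By Theorem \ref{thm:main} and Lemma \ref{lem:bij}, $W$ and $W'$ are
$\Gamma$-equidecomposable with Borel pieces.

Jordan measurable pieces would give a Riemann integrable flow whose divergence is
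$f$ almost everywhere. On $I_n$ the value of $\sigma_{L_n}f_n$ is a Riemann sum
for $\int u=1$. For $j>n$ the function $\sigma_{L_n}f_j$ vanishes outside
$I_j+Q_{D_j}$, and these sets have total measure less than $|I_n|$. So for all
large $n$ we have $\sigma_{L_n}f\ge\frac12$ on a set of positive measure. This
contradicts \eqref{eq:riemann}.
\end{proof}

\begin{rem}
In the proof of Theorem \ref{thm:main}, unique ergodicity enters only through
Lemma \ref{lem:cover}. The proof also covers actions with finitely many ergodic
measures: take their average for $m$, and divide $\delta_n'$ by their number. We
do not know whether the theorem holds for all Borel actions of $\Z^d$, nor whether
it holds with $\eps=0$.
\end{rem}

\begin{thebibliography}{EGKL}

\bibitem[Alb]{Alb} G.~Alberti, Rank one property for derivatives of functions with
bounded variation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 123 (1993), 239--274.

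\bibitem[ACP]{ACP} G.~Alberti, M.~Cs\"ornyei, D.~Preiss, Structure of null sets in
the plane and applications, in: \emph{European Congress of Mathematics}, Eur.
Math. Soc., Z\"urich, 2005, 3--22.

\bibitem[AM]{AM} G.~Alberti, A.~Marchese, On the differentiability of Lipschitz
functions with respect to measures in the Euclidean space, \emph{Geom. Funct.
Anal.} 26 (2016), 1--66.

\bibitem[BG]{BG} M.~Baake, U.~Grimm, \emph{Aperiodic Order. Vol.~1: A Mathematical
Invitation}, Cambridge University Press, 2013.

\bibitem[BKS]{BKS} M.~Bowen, G.~Kun, M.~Sabok, Perfect matchings in hyperfinite
graphings, arXiv:2106.01988.

\bibitem[CS]{CS} T.~Cie\'sla, M.~Sabok, Measurable Hall's theorem for actions of
abelian groups, \emph{J. Eur. Math. Soc.} 24 (2022), 2751--2773.

\bibitem[DPR]{DPR} G.~De Philippis, F.~Rindler, On the structure of
$\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016),
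1017--1039.

\bibitem[DO]{DO} M.~Duneau, C.~Oguey, Displacive transformations and
quasicrystalline symmetries, \emph{J. Physique} 51 (1990), 5--19.

\bibitem[EGKL]{EGKL} M.~Etkind, S.~Grepstad, M.~Kolountzakis, N.~Lev, Bounded
remainder sets, bounded distance equivalent cut-and-project sets, and
equidecomposability, preprint, 2025.

\bibitem[Fan]{Fan} K.~Fan, Minimax theorems, \emph{Proc. Nat. Acad. Sci. U.S.A.} 39
(1953), 42--47.

\bibitem[FG]{FG} D.~Frettl\"oh, A.~Garber, Pisot substitution sequences, one
dimensional cut-and-project sets and bounded remainder sets with fractal boundary,
\emph{Indag. Math.} 29 (2018), 1114--1130.

\bibitem[FGS]{FGS} D.~Frettl\"oh, A.~Garber, L.~Sadun, Number of bounded distance
equivalence classes in hulls of repetitive Delone sets, \emph{Discrete Contin.
Dyn. Syst.} 42 (2022), 1403--1414.

\bibitem[FSS]{FSS} D.~Frettl\"oh, Y.~Smilansky, Y.~Solomon, Bounded displacement
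non-equivalence in substitution tilings, \emph{J. Combin. Theory Ser. A} 177
(2021), 105326.

\bibitem[GJ]{GJ} S.~Gao, S.~Jackson, Countable abelian group actions and
hyperfinite equivalence relations, \emph{Invent. Math.} 201 (2015), 309--383.

\bibitem[Gar]{Gar} R.~J.~Gardner, Measure theory and some problems in geometry,
\emph{Atti Sem. Mat. Fis. Univ. Modena} 39 (1991), 51--72.

\bibitem[GMP]{GMP} \L.~Grabowski, A.~M\'ath\'e, O.~Pikhurko, Measurable circle
squaring, \emph{Ann. of Math.} 185 (2017), 671--710.

\bibitem[Gre]{Gre} S.~Grepstad, Bounded distance equivalence of cut-and-project
sets and equidecomposability, arXiv:2409.05450.

\bibitem[Kec]{Kec} A.~S.~Kechris, \emph{Classical Descriptive Set Theory},
Springer, 1995.

\bibitem[KS]{KS} M.~Kelly, L.~Sadun, Pattern equivariant mass transport in
aperiodic tilings and cohomology, \emph{Int. Math. Res. Not.} (2021).

\bibitem[La1]{La1} M.~Laczkovich, Equidecomposability and discrepancy; a solution
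of Tarski's circle-squaring problem, \emph{J. Reine Angew. Math.} 404 (1990),
77--117.

\bibitem[La2]{La2} M.~Laczkovich, Uniformly spread discrete sets in $\R^d$,
\emph{J. London Math. Soc.} 46 (1992), 39--57.

\bibitem[MU]{MU} A.~S.~Marks, S.~T.~Unger, Borel circle squaring, \emph{Ann. of
Math.} 186 (2017), 581--605.

\bibitem[MNP]{MNP} A.~M\'ath\'e, J.~A.~Noel, O.~Pikhurko, Circle squaring with
pieces of small boundary and low Borel complexity, arXiv:2202.01412.

\bibitem[Slu]{Slu} K.~Slutsky, Katok's special representation theorem for
multidimensional Borel flows, \emph{Ergodic Theory Dynam. Systems} 44 (2024).

\bibitem[SS1]{SS1} Y.~Smilansky, Y.~Solomon, A dichotomy for bounded displacement
equivalence of Delone sets, \emph{Ergodic Theory Dynam. Systems} 42 (2022),
arXiv:2011.00106.

\bibitem[SS2]{SS2} Y.~Smilansky, Y.~Solomon, BiLipschitz and bounded displacement
equivalence of Delone sets, arXiv:2609.01763.

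\bibitem[Ste]{Ste} E.~M.~Stein, \emph{Singular Integrals and Differentiability
Properties of Functions}, Princeton University Press, 1970.

\end{thebibliography}

\end{document}
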